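\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Projections of self-similar sets with an arbitrary transformation group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K\subseteq\R^d$ be a self-similar set, with no separation condition, and let $\G$ be the closed group generated by the orthogonal parts of its defining maps. We prove that if the identity component $\G_0$ acts irreducibly, then $\dim_H g(K)=\min\{\dim_H K,l\}$ for every continuously differentiable map $g$ into $\R^l$ of rank $l$. For each $1\le l<d$ this is the weakest possible assumption on $\G$. It replaces transitivity on the Grassmannian in theorems of Hochman and Shmerkin and of Farkas. More generally, for any $\G$ we show that every linear image of a self-similar measure is exact dimensional, and we give a formula for its dimension in terms of the projections onto $\G_0$-invariant subspaces. We deduce that the Hausdorff and box dimensions of every linear image of $K$ agree. We also characterise the pairs of a group and a projection for which the dimension never drops. This settles problems left open by Algom and Shmerkin.
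\end{abstract}

\section{Introduction}

\subsection{Overview}

Write $\Pi_M$ for the orthogonal projection onto a subspace $M$ of $\R^d$. Marstrand \cite{Mar} and Mattila \cite{Mat} proved that a Borel set $K$ satisfies
\begin{equation}\label{eq:marstrand}
\dim_H\Pi_M(K)=\min\{\dim_HK,l\}
\end{equation}
for almost every $l$-dimensional $M$. When $K$ is self-similar one hopes to decide whether (\ref{eq:marstrand}) holds for a given $M$. The answer depends on the group $\T$ generated by the orthogonal parts of the defining maps.

In the plane, Peres and Shmerkin \cite{PS} obtained (\ref{eq:marstrand}) for all lines when $\T$ contains an irrational rotation. Hochman and Shmerkin \cite{HS} treated all dimensions, and also differentiable maps and self-similar measures. They assumed strong separation and that $\T$ has a dense orbit in the Grassmannian. The separation assumption was removed by Farkas \cite[Theorem 1.6]{Farkas} for sets and by Falconer and Jin \cite{FJ} for measures. At the other extreme, if $\T$ is finite then some projection has dimension less than the similarity dimension \cite[Theorem 1.2]{Farkas}.

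For $d\ge3$ there are many groups between these two cases. The strongest earlier result for them that we know of is due to Algom and Shmerkin \cite{AS}. They showed that $\Pi_M$ preserves the dimension of self-similar measures if the orbit of $M$ under $\overline\T$ contains the $l$-dimensional osculating spaces of a non-degenerate curve. Their proof applies the restricted projection theorem of Gan, Guo and Wang \cite{GGW} to the orbit. For connected groups their criterion is sharp when $l=1$ or $l=d-1$, but it leaves the other ranks open. They also proved that the dimension of the projected measure is almost everywhere constant on each orbit, and asked whether it is constant. More recent work \cite{ARW,JS} concerns absolute continuity of projections, under a spectral gap or when $\overline\T=SO(d)$.

We treat all groups and all ranks. It turns out that there need not be any projection theorem for general sets along the orbit of $M$ (Example \ref{ex:matrices}). The only obstructions for self-similar sets come from subspaces with finite orbit.

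\subsection{Definitions and notations}

A \emph{self-similar iterated function system} (SS-IFS) is a finite family of maps $S_i(x)=r_iT_i(x)+v_i$, $i\in\mathcal I$, where $0<r_i<1$, $v_i\in\R^d$ and $T_i$ belongs to the orthogonal group $\mathbb O_d$. Its \emph{attractor} is the nonempty compact set $K$ with $K=\bigcup_iS_i(K)$. A strictly positive probability vector $(p_i)$ determines a \emph{self-similar measure}, the probability measure $\mu$ with $\mu=\sum_ip_iS_i\mu$. Here $g\mu$ denotes the image of $\mu$ under $g$. For a word $\ii=i_1\ldots i_n$ we put $S_\ii=S_{i_1}\circ\dots\circ S_{i_n}$, and we write $r_\ii$ and $T_\ii$ for its ratio and orthogonal part. Let $r_{\min}=\min_ir_i$.

The $T_i$ generate the \emph{transformation group} $\T$. Its closure $\G$ is a compact Lie group, with Haar probability measure $\lambda$ and identity component $\G_0$. Let
\[
\W=\{W\subseteq\R^d:\ W\text{ is a $\G_0$-invariant linear subspace}\}.
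\]
These are the subspaces whose $\G$-orbit is finite. The family $\W$ is closed under sums, intersections, orthogonal complements and the action of $\G$. We call $\G_0$ \emph{irreducible} if $\W=\{\{0\},\R^d\}$. The Grassmannian of $l$-dimensional subspaces is $G_{d,l}$.

A measure $\nu$ is \emph{exact dimensional} if $\log\nu(B(x,r))/\log r$ converges as $r\to0$, for $\nu$-almost every $x$, to a constant. This constant is denoted by $\dim\nu$. For a subspace, $\dim$ is the linear dimension. No separation condition is assumed in our results.

\subsection{Statement of results}

Our first theorem gives the optimal form of \cite[Theorem 1.6]{Farkas}.

\begin{thm}\label{thm:irred}
Let $1\le l<d$. Consider an SS-IFS in $\R^d$ with attractor $K$ and self-similar measure $\mu$, and assume that $\G_0$ is irreducible. Let $g$ be a continuously differentiable map from a neighbourhood of $K$ to $\R^l$.

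(i) If $g'(x)$ has rank $l$ for some $x\in K$, then $\dim_Hg(K)=\min\{\dim_HK,l\}$.

(ii) If $g'(x)$ has rank $l$ for all $x\in K$, then $g\mu$ is exact dimensional and $\dim g\mu=\min\{\dim\mu,l\}$.

\noindent Conversely, let $\G\subseteq\mathbb O_d$ be a closed group such that $\G_0$ is not irreducible. Then there are an SS-IFS with $\overline\T=\G$ and $M\in G_{d,l}$ for which (\ref{eq:marstrand}) fails.
\end{thm}

If $\T$ has a dense orbit in the connected manifold $G_{d,l}$, then $\G_0$ is transitive on it, and hence irreducible. Irreducibility is much weaker. It holds for an action of $SO(3)$ in every odd dimension, and for the adjoint action of every compact connected simple Lie group.

Theorem \ref{thm:irred} comes from the following formula, which is our main result.

\begin{thm}\label{thm:formula}
Let $\mu$ be a self-similar measure on $\R^d$ and let $L:\R^d\to\R^k$ be linear. Then $L\mu$ is exact dimensional and
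\begin{equation}\label{eq:formula}
\dim L\mu=\min_{W\in\W}\big\{\dim\Pi_W\mu+\dim L(W^\perp)\big\}.
\end{equation}
Moreover, $\dim LO\mu=\dim L\mu$ for every $O\in\G$.
\end{thm}

The last assertion answers the question from \cite{AS} mentioned above. For $L=\Pi_M$ the second term in (\ref{eq:formula}) is $\dim M-\dim(M\cap W)$. The measures $\Pi_W\mu$ are themselves graph directed self-similar measures. We do not evaluate their dimensions, which depend on their overlaps. In particular, (\ref{eq:formula}) is a tautology when $\T$ is finite.

For sets the formula becomes a variational principle. Let $\mathcal M$ be the family of self-similar measures of those finite subfamilies of $\{S_\ii\}$ whose orthogonal parts generate a dense subgroup of $\G_0$.

\begin{thm}\label{thm:sets}
Let $K\subseteq\R^d$ be the attractor of an SS-IFS and let $L:\R^d\to\R^k$ be linear. Then the box dimension of $L(K)$ exists and
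\[
\dim_HL(K)=\dim_BL(K)=\sup_{\nu\in\mathcal M}\ \min_{W\in\W}\big\{\dim\Pi_W\nu+\dim L(W^\perp)\big\}.
\]
If $g$ is continuously differentiable near $K$ and $g'(x)=L$ for some $x\in K$, then $\dim_Hg(K)\ge\dim_HL(K)$.
\end{thm}

Finally we find the exact condition for an individual projection. For $W\in\W$, let $\Phi_W$ be the largest convex function on $[0,d]$ such that $\Phi_W(\dim F)\le\dim\Pi_W(F)$ for every $\G$-invariant subspace $F$.

\begin{thm}\label{thm:criterion}
Let $\G\subseteq\mathbb O_d$ be a closed group, let $1\le l<d$ and $M\in G_{d,l}$. The following are equivalent:

(i) $\dim\Pi_M\mu=\min\{\dim\mu,l\}$ for every self-similar measure with $\overline\T=\G$;

(ii) $\dim_H\Pi_M(K)=\min\{\dim_HK,l\}$ for every self-similar set with $\overline\T=\G$;

(iii) $\dim(M\cap W)\le\Phi_W(l)$ for every $W\in\W$.
\end{thm}

We always have $\dim\Pi_W(F)\ge\max\{0,\dim F+\dim W-d\}$. If $\G$ is connected then $F=W^\perp$ is allowed, so $\Phi_W(l)=\max\{0,l+\dim W-d\}$. In this case (iii) says that \emph{$M$ is in general position with respect to every invariant subspace}.

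The proofs use entropy. In Section \ref{sec:alpha} we attach to $L$ a number $\alpha(L)$, the entropy dimension of $LO\mu$ averaged over $O\in\G$. That section follows ideas of \cite{HS,FJ,AS}. The main step is Proposition \ref{prop:dichotomy}: either $L$ retains all the entropy that it can see, or $L\mu$ is saturated in some direction. In the second case we factor out this direction and use induction on the rank. The point is that a random rotation separates the projected cylinders exponentially well, so no separation has to be assumed.

The comparison of two exponentially related scales, and the growth of entropy under convolution, are ideas of Hochman \cite{H1,H2}. The linearisation in Section \ref{sec:dichotomy} follows \cite{H2} and B\'ar\'any, Hochman and Rapaport \cite{BHR}. An inverse theorem is also combined with induction on the target dimension by Ma{\l}ysz \cite{Mal}, for fractal interpolation functions.

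\section{Preliminaries}

Logarithms are to base $2$. The letter $C$ and the notation $O(\cdot)$ stand for constants that may depend on the SS-IFS, the weights, the ambient dimensions and a bound for the norms of the maps involved. They never depend on the scales.

\subsection{Entropy}

For a bounded random vector $Y$ in $\R^k$ and $\tau\in\R$, let $[Y]_\tau=\lfloor2^\tau Y\rfloor\in\mathbb Z^k$. Let $H_\tau(Y)$ be the Shannon entropy of $[Y]_\tau$. We write $H_\tau(Y\mid\xi)$ for conditional entropy, and $H_\tau(Y\mid\xi=\cdot)$ for the random variable of which it is the mean. We use the following standard facts, also in conditional form. The constants depend on $R$ and the dimensions.

\begin{itemize}
\item[(E1)] $H_\tau(aY)=H_{\tau+\log a}(Y)$ for $a>0$. If $|Y'-F(Y)|\le R2^{-\tau}$ and $F$ is $R$-Lipschitz, then $H([Y']_\tau\mid[Y]_\tau)\le C$. So isometries, bounded dilations and perturbations of size $O(2^{-\tau})$ change $H_\tau$ by $O(1)$.
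\item[(E2)] If $Y$ lies in a ball of radius $R$ in a $j$-dimensional subspace, then $H_\tau(Y)\le j\tau+C$ for $\tau\ge0$.
\item[(E3)] If $\E|Y-y(\xi)|^2\le R^24^{-\tau}$ for some function $y$, then for every integer $m\ge0$
\[
H_{\tau+m}(Y)-H_\tau(Y)\ge H_{\tau+m}(Y\mid\xi)-C.
\]
\item[(E4)] If $Y,Z_1,\dots,Z_J$ are independent and the $Z_j$ have the same law, then
\[
H_\tau(Y+Z_1+\dots+Z_J)\le H_\tau(Y)+J\big(H_\tau(Y+Z_1)-H_\tau(Y)\big)+CJ.
\]
\end{itemize}

In (E3) the left side is $H([Y]_{\tau+m}\mid[Y]_\tau)$, which is at least $H_{\tau+m}(Y\mid\xi)-H_\tau(Y\mid\xi)$. The last term is bounded, because an integer vector with bounded second moment has bounded entropy. Fact (E4) is the Kaimanovich--Vershik inequality \cite{KV}, applied to $[Y]_\tau$ and $[Z_j]_\tau$; see \cite{H1}.

If the law $\nu$ of $Y$ is exact dimensional, then $H_n(Y)/n\to\dim\nu$ \cite{FLR}. For the relations between local dimensions of measures and Hausdorff and packing dimensions of sets, see \cite[Chapter 10]{Fal}.

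\subsection{Self-similar measures}

After a translation we may assume that $0\in K$. Let $\omega=\omega_1\omega_2\ldots$ be independent letters with law $(p_i)$. Then $X=\lim_nS_{\omega_1\ldots\omega_n}(0)$ has law $\mu$. For $\tau\ge0$, let $\omega(\tau)$ be the shortest prefix $\ii$ of $\omega$ with $r_\ii\le2^{-\tau}$. Then
\[
r_{\min}2^{-\tau}\le r_{\omega(\tau)}\le2^{-\tau},\qquad X=S_{\omega(\tau)}(X'),
\]
where $X'$ has law $\mu$ and is independent of $\omega(\tau)$. For $n\ge1$ the word $\omega(n)$ takes at most $2^{Cn}$ values. Put $\chi=-\sum_ip_i\log r_i$.

\begin{thm}[{Feng and Hu \cite[Theorem 2.8]{FH}}]\label{thm:FH}
For any SS-IFS, the image of an ergodic shift-invariant measure under the coding map is exact dimensional. For a self-similar measure,
\[
\dim\mu=\big(H(\omega_1)-H(\omega_1\mid X)\big)/\chi .
\]
\end{thm}

\subsection{Orthogonal transformations}

By compactness, the semigroup $\{T_\ii\}$ is dense in $\G$.

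\begin{lem}\label{lem:equi}
For every continuous $\phi:\G\to\R$ we have $\frac1n\int_0^n\E\,\phi(T_{\omega(\tau)})\,d\tau\to\int\phi\,d\lambda$.
\end{lem}

\begin{proof}
Let $\sigma_J=-\log r_{\omega_1\ldots\omega_J}$ and $\widetilde\phi(O)=-\sum_ip_i\phi(OT_i)\log r_i$. Since $\omega(\tau)=\omega_1\ldots\omega_j$ for $\sigma_{j-1}<\tau\le\sigma_j$,
\[
\E\int_0^{\sigma_J}\phi(T_{\omega(\tau)})\,d\tau=\sum_{j=0}^{J-1}\E\,\widetilde\phi(T_{\omega_1\ldots\omega_j}).
\]
Any weak limit of the Ces\`aro averages of the laws of $T_{\omega_1\ldots\omega_j}$ is invariant under convolution with $\sum_ip_i\delta_{T_i}$, and so equals $\lambda$. Hence the right side is $J\chi\int\phi\,d\lambda+o(J)$. Now take $J=\lfloor n/\chi\rfloor$ and note that $\E|\sigma_J-n|=o(n)$.
\end{proof}

\begin{lem}\label{lem:sublevel}
Let $L:\R^d\to\R^k$ be linear and let $W$ be the smallest element of $\W$ containing $(\ker L)^\perp$. There are $C,\theta>0$ such that, for all $z\in\R^d$ and $\eps>0$,
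\[
\lambda\{O\in\G:|LOz|<\eps|\Pi_WOz|\}\le C\eps^\theta.
\]
\end{lem}

\begin{proof}
We have $L=L\Pi_W$, and $\Pi_W$ commutes with $\G_0$. Working on each coset $\G_0O_1$ and replacing $z$ by $\Pi_WO_1z$, we see that it suffices to bound $\lambda\{O\in\G_0:|LOz|<\eps\}$ for unit vectors $z\in W$. The subspaces $O^{-1}(\ker L)^\perp$, $O\in\G_0$, span $W$. So $O\mapsto LOz$ does not vanish identically on $\G_0$. By compactness, one of its coordinates has supremum norm at least $c>0$, with $c$ independent of $z$.

These coordinates lie in a fixed finite-dimensional space of real analytic functions on the compact connected manifold $\G_0$. The nonzero functions $f$ in such a space satisfy $\lambda\{|f|<\eps\|f\|_\infty\}\le C\eps^\theta$. Indeed, \cite[Proposition 3.4]{KM} gives this estimate on a small ball about any point, with the supremum taken over that ball. By analyticity this supremum is a norm on the space, so it is comparable to $\|f\|_\infty$. Finitely many balls cover $\G_0$.
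\end{proof}

\section{The average entropy of linear images}\label{sec:alpha}

For a linear map $L:\R^d\to\R^k$ let
\[
h_\tau(L)=H_\tau(LX),\qquad\overline h_\tau(L)=\int_\G h_\tau(LO)\,d\lambda(O).
\]
By (E1), $|h_m(L)-h_m(L')|\le C$ whenever $\|L-L'\|=O(2^{-m})$.

\begin{lem}\label{lem:alpha}
The limit $\alpha(L)=\lim_n\overline h_n(L)/n$ exists, and $\alpha(\rho LO)=\alpha(L)$ for $\rho>0$ and $O\in\G$. The function $\alpha$ is lower semi-continuous. If $\LL$ is a compact set of linear maps and $\beta<\min_\LL\alpha$, then there is $n_0$ such that $h_n(L)\ge\beta n$ for all $n\ge n_0$ and $L\in\LL$.
\end{lem}

\begin{proof}
Fix $R$ and consider maps with $\|L\|\le R$. Given $\omega(\tau)=\ii$, we have $LX=LS_\ii(0)+r_\ii LT_\ii X'$. So (E3) and (E1) give
\begin{equation}\label{eq:superadd}
h_{\tau+m}(L)-h_\tau(L)\ge\E\,h_m(LT_{\omega(\tau)})-C.
\end{equation}
Replace $L$ by $LO$ and integrate over $O$. This gives $\overline h_{n+m}\ge\overline h_n+\overline h_m-C$. Therefore $\alpha(L)$ exists and equals $\sup_m(\overline h_m(L)-C)/m$. The invariance is clear. If $\|L-L'\|\le2^{-m}$ then $\alpha(L')\ge(\overline h_m(L)-C)/m$, which gives lower semi-continuity.

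Next integrate (\ref{eq:superadd}) over $0\le\tau\le n-m$. The left side telescopes to at most $m(h_n(L)+C)$. To estimate the right side, partition $\G$ into finitely many sets of diameter at most $2^{-m}$ with $\lambda$-null boundaries. On each of them $O\mapsto h_m(LO)$ varies by at most $C$. By Lemma \ref{lem:equi} there is $n_0(m)$, independent of $L$, such that
\[
h_n(L)/n\ge(\overline h_m(L)-C)/m\qquad(n\ge n_0(m)).
\]
For each $L\in\LL$ we can choose $m$ so that the right side exceeds $\beta$ throughout a neighbourhood of $L$. Finitely many of these neighbourhoods cover $\LL$.
\end{proof}

The next proposition is a form of the local entropy averages method of \cite{HS}.

\begin{prop}\label{prop:hausdorff}
Let $g$ be a continuously differentiable map from a neighbourhood of $K$ to $\R^k$. Then the lower local dimension of $g\mu$ is at least $\min_{x\in K}\alpha(g'(x))$ almost everywhere.
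\end{prop}

\begin{proof}
Let $\beta<\min_K\alpha(g'(x))$. By Lemma \ref{lem:alpha}, for all large $m$ we have $h_m(g'(x)O)\ge\beta m$ for all $x\in K$ and $O\in\G$. Fix such an $m$ and put
\[
Y=g(X),\qquad Y_j=g(S_{\omega(jm)}(0)),\qquad q_j=[Y_j]_{jm}.
\]
Then $|Y-Y_j|\le C2^{-jm}$. If $j$ is large and $\omega(jm)=\ii$, the uniform differentiability of $g$ on $K$ gives
\[
Y_{j+1}=Y_j+r_\ii\,g'(S_\ii(0))T_\ii X'+O(2^{-(j+1)m}).
\]
Hence $H(q_{j+1}\mid\omega(jm)=\ii)\ge\beta m-C$.

Let $I_j=-\log\PP(q_{j+1}\mid q_0,\dots,q_j)$, evaluated at the actual values of the variables. The word $\omega(jm)$ determines $q_0,\dots,q_j$. So Gibbs' inequality gives $\E(I_j\mid\omega(jm))\ge\beta m-C$ for large $j$. Given $q_j$, there are at most $C2^{km}$ possible values of $q_{j+1}$, so $\sup_j\E I_j^2<\infty$. Also $I_j$ is determined by $\omega((j+1)m)$. By the strong law for martingale differences, almost surely
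\[
-\log\PP(q_0,\dots,q_J)=\sum_{j<J}I_j\ge J(\beta m-C)\quad\text{for all large }J.
\]
Let $\Omega_n$ be the event that this holds for all $J\ge n$. If $Y$ lies in a given ball $B$ of radius $2^{-Jm}$, then each $q_j$ with $j\le J$ has at most $C$ possible values. Thus
\[
\PP(\Omega_n\cap\{Y\in B\})\le2^{-J(\beta m-C)}\qquad(J\ge n).
\]
By the mass distribution principle, $g\mu$ vanishes on Borel sets of Hausdorff dimension less than $\beta-C/m$. Now let $m\to\infty$.
\end{proof}

The following lemma is essentially known; compare \cite{FJ}.

\begin{lem}\label{lem:invariant}
If $W\in\W$, then $\Pi_W\mu$ is exact dimensional and $\dim\Pi_W\mu=\alpha(\Pi_W)$.
\end{lem}

\begin{proof}
We may assume that $w=\dim W>0$. Let $W_1,\dots,W_q$ be the $\G$-orbit of $W$, and let $L_a$ be $\Pi_{W_a}$ followed by a linear isometry onto $\R^w$. If $T_i^{-1}W_a=W_b$, then $L_aS_i=F_{a,i}L_b$ for a similarity $F_{a,i}$ of $\R^w$ with ratio $r_i$. Consider the Markov chain that moves from $(a,i)$ to $(b,i')$ with probability $p_{i'}$. It is irreducible, and its stationary law gives $(a,i)$ the mass $p_i/q$. The coding map of $\{F_{a,i}\}$ sends this Markov measure to $q^{-1}\sum_aL_a\mu$, which is therefore exact dimensional by Theorem \ref{thm:FH}.

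Each $L_a\mu$ is absolutely continuous with respect to this sum, so it is exact dimensional with the same dimension. Since $\Pi_WO=O\Pi_{O^{-1}W}$, it follows that $h_n(\Pi_WO)/n\to\dim\Pi_W\mu$ for every $O\in\G$. Now integrate over $O$.
\end{proof}

\section{Entropy growth under convolution}

For a unit vector $e\in\R^k$, let $P_e$ be the orthogonal projection onto $e^\perp$. In this section we fix $L:\R^d\to\R^k$, write $\alpha=\alpha(L)$, and assume that for some $0<\eta\le1$
\begin{equation}\label{eq:unsat}
\alpha(P_eL)\ge\alpha-1+\eta\quad\text{for all unit vectors }e\in\R^k.
\end{equation}
Let $\LL=\{\rho LO:r_{\min}^2\le\rho\le1,\ O\in\G\}$. The next proposition can be derived from Hochman's inverse theorem \cite[Theorem 2.8]{H2}. We give a direct proof along the same lines.

\begin{prop}\label{prop:growth}
Assume (\ref{eq:unsat}), and let $0<\eps<1$ and $R>0$. There are $\delta>0$ and $N_0$ with the following property. Let $N\ge N_0$ and $A\in\LL$. Let $Z$ be independent of $X$ and take values in a ball of radius $R$ in $\R^k$. If $H_N(Z)\ge\eps N$, then
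\[
H_N(AX+Z)\ge(\alpha+\delta)N.
\]
\end{prop}

\begin{proof}
\emph{Step 1: active scales.} Put $C_1=1+k\log3+k$ and fix an integer $b\ge4C_1/\eps$. For an integer $s\ge0$, let $Z^+,Z^-$ be copies of $Z$ that have the same value of $[\,\cdot\,]_s$ and are conditionally independent given this value. Call $s$ \emph{active} if
\[
\PP(|Z^+-Z^-|\ge2^{-s-b})\ge1/b.
\]
We have $H_{s+b}(Z)-H_s(Z)=H([Z^+]_{s+b}\mid Z^-)\le kb$. If $s$ is not active, this is at most $C_1$. To see this, distinguish whether $|Z^+-Z^-|<2^{-s-b}$; in that case $[Z^+]_{s+b}$ has at most $3^k$ possible values. On the other hand,
\[
\sum_{s=0}^{N-1}\big(H_{s+b}(Z)-H_s(Z)\big)\ge b\eps N-b(kb+C).
\]
Hence, for large $N$, at least $cN$ of the scales $0\le s<N$ are active, where $c=\eps/(2k)$.

\emph{Step 2: adding many copies.} Let $\eps'=c\eta/4$. By Lemma \ref{lem:alpha}, all large $m$ satisfy
\[
h_m(A)\ge(\alpha-\eps'/2)m,\qquad h_m(P_eA)\ge(\alpha-1+\eta-\eps'/2)m
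\]
for all $A\in\LL$ and all $e$. Let $Y=AX+Z_1+\dots+Z_J$, where the $Z_j$ are copies of $Z$, independent of each other and of $\omega$. We claim that if $m$ is large, and $J$ is large in terms of $k,b,m$, then for $s\ge m$
\begin{equation}\label{eq:increments}
H_s(Y)-H_{s-m}(Y)\ge\begin{cases}(\alpha-\eps')m&\text{for every }s,\\(\alpha+\eta-\eps')m&\text{for active }s.\end{cases}
\end{equation}
The constants $C$ in the proof of this claim do not depend on $m$ or $J$. Put $\ii=\omega(s-m)$. The first bound follows from (E3) with $\xi=(\ii,Z_1,\dots,Z_J)$, as in (\ref{eq:superadd}).

Let $s$ be active. Take independent copies $(Z_j^+,Z_j^-)$ of the pair in Step 1 and independent fair signs $\sigma_j$. We may realise $Z_j$ as
\[
Z_j=\tfrac12(Z_j^++Z_j^-)+\sigma_j2^{-s}D_j,\qquad D_j=2^{s-1}(Z_j^+-Z_j^-).
\]
Here $|D_j|\le\sqrt k$, and $|D_j|\ge2^{-b-1}$ with probability at least $1/b$. By the law of large numbers and the pigeonhole principle, we can choose $J=J(k,b,m)$ so that the following event has probability at least $1-1/m$: there are a set $\J$ of $4^m$ indices and a vector $v$ with
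\[
|v|\ge2^{-b-1},\qquad|D_j-v|\le4^{-m}\quad(j\in\J).
\]
Choose $\J$ and $v$ as measurable functions of the pairs, with $\J=\emptyset$ off this event. Let $\xi$ consist of $\ii$, all the pairs, and the signs $\sigma_j$ with $j\notin\J$. Then
\[
2^sY=y(\xi)+Y'+\sum_{j\in\J}\sigma_jD_j,\qquad Y'=2^sr_\ii AT_\ii X'.
\]
Given $\xi$, the remaining signs are fair and independent of each other and of $Y'$. The last two terms have second moment at most $C4^m$. So (E3) bounds the left side of (\ref{eq:increments}) below by $H_s(Y\mid\xi)-C$.

Fix a value of $\xi$ with $\J\ne\emptyset$, and let $e=v/|v|$ and $B=\sum_{j\in\J}\sigma_j$. Then $\sum_{j\in\J}\sigma_jD_j$ is within distance $1$ of $Bv$. Splitting $Y'+Bv$ into its components along $e^\perp$ and $e$, we get
\[
H_s(Y\mid\xi=\cdot)\ge H_0(P_eY')+H_0\big(\langle Y',e\rangle+B|v|\ \big|\ Y'\big)-C.
\]
The first term is $h_m(P_eAT_\ii)+O(1)$. The atoms of $B$ have mass at most $2^{-m}$, and the values of $B|v|$ are $2^{-b}$-separated. So the second term is at least $m-b$. The event $\J=\emptyset$ has probability at most $1/m$, and so costs at most $k+1$ on average. Therefore
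\[
H_s(Y\mid\xi)\ge(\alpha+\eta-\eps'/2)m-b-C.
\]
This proves (\ref{eq:increments}) for large $m$. From now on $m$ and $J$ are fixed.

\emph{Step 3: conclusion.} For large $N$, (\ref{eq:increments}) and Step 1 give
\[
H_N(Y)\ge\frac1m\sum_{s=m}^N\big(H_s(Y)-H_{s-m}(Y)\big)\ge(\alpha+c\eta/2)N.
\]
By (E4) and Lemma \ref{lem:alpha},
\[
JH_N(AX+Z)\ge H_N(Y)+(J-1)h_N(A)-CJ\ge(J\alpha+c\eta/2)N-o(N),
\]
uniformly in $A$ and $Z$. So $\delta=c\eta/(4J)$ has the required property.
\end{proof}

\section{Linear images of self-similar measures}\label{sec:dichotomy}

In this section we prove Theorem \ref{thm:formula}. The following dichotomy provides the inductive step.

\begin{prop}\label{prop:dichotomy}
Let $L:\R^d\to\R^k$ be linear, $k\ge1$, and let $W$ be the smallest element of $\W$ containing $(\ker L)^\perp$. Then either $\alpha(L)\ge\alpha(\Pi_W)$, or $\alpha(L)\ge1+\alpha(P_eL)$ for some unit vector $e\in\R^k$.
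\end{prop}

\begin{proof}
Suppose that both alternatives fail. Write $\alpha=\alpha(L)$ and $\gamma=\alpha(\Pi_W)-\alpha>0$. By lower semi-continuity and the compactness of the sphere, (\ref{eq:unsat}) holds for some $\eta>0$.

Let $E$ be the linear span of $K$. It is invariant under every $T_i$, since $r_iT_i(K)=S_i(K)-S_i(0)$. Identify the space of affine maps $E\to\R^k$ with a Euclidean space. Let $O$ have law $\lambda$ and be independent of $\omega$. For large $n$ put
\[
\ii=\omega(n),\qquad\psi=LO\circ S_\ii|_E,\qquad Y=LOX=\psi(X').
\]

\emph{Step 1: $\psi$ has entropy below the scale $2^{-n}$.} The map $\psi$ is within $O(2^{-n})$ of the constant map $Y$. Hence $H_n(\psi\mid O)\le\overline h_n(L)+C=\alpha n+o(n)$.

Apply Lemma \ref{lem:sublevel} to the at most $2^{Cn}$ vectors $z=S_\ii(0)-S_{\ii'}(0)$, where $\ii,\ii'$ are possible values of $\omega(n)$. We find an integer $\kappa\ge2$, independent of $n$, such that outside a set of $O$ of measure $C2^{-n}$,
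\[
|LOz|\ge2^{-(\kappa-1)n}|\Pi_WOz|\quad\text{for all these }z.
\]
For such $O$, the value of $[\psi]_{\kappa n}$ determines $\Pi_WOS_\ii(0)$, and hence $\Pi_WOX$, up to $O(2^{-n})$. Integrating over $O$ gives $H_{\kappa n}(\psi\mid O)\ge\overline h_n(\Pi_W)-C$. Thus
\begin{equation}\label{eq:excess}
H_{\kappa n}(\psi\mid O)-H_n(\psi\mid O)\ge\gamma n-o(n).
\end{equation}

Let $N$ be a large integer, to be fixed below, and let $n\to\infty$ through multiples of $N$. We consider the scales $s\in\mathcal S=\{n+N,n+2N,\dots,\kappa n-N\}$. Put
\[
\Delta_s=H_{s+N}(\psi\mid O)-H_s(\psi\mid O).
\]
By (\ref{eq:excess}), the average of $\Delta_s$ over $\mathcal S$ is at least $\gamma N/\kappa$ for large $n$.

\emph{Step 2: linearisation.} Fix $s\in\mathcal S$. Let $\omega'$ be the sequence that follows $\ii$ in $\omega$, and put $\jj=\omega'(s-n)$, so that $X'=S_\jj(X'')$. Let $\xi=(O,[\psi]_s,\jj)$. Given $\xi$, the point $X''$ has law $\mu$ and is independent of $\psi$. Choose, as a function of $\xi$, a possible value $\ii_0$ of $\ii$ that gives the observed $[\psi]_s$. Set
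\[
Z=2^s\psi(S_\jj(0)),\qquad A=2^sr_{\ii_0}r_\jj\,LOT_{\ii_0}T_\jj\in\LL.
\]
The linear part of $\psi$ differs from $r_{\ii_0}LOT_{\ii_0}|_E$ by $O(2^{-s})$, and $r_\jj\le2^{-(s-n)}\le2^{-N}$. Therefore
\[
2^sY=Z+AX''+O(2^{-N}).
\]
Given $\xi$, the vector $Z$ lies in a ball whose radius $R$ does not depend on $n,N,s$. By (E3), applied conditionally on $O$, and by (E1),
\begin{equation}\label{eq:linearised}
\overline h_{s+N}(L)-\overline h_s(L)\ge H_N(Z+AX''\mid\xi)-C.
\end{equation}

\emph{Step 3: $Z$ inherits entropy from $\psi$.} Choose an affine basis $x_0,\dots,x_u$ of $E$ inside $K$. Choose $\rho>0$ so small that, whenever $y_a\in B_a:=E\cap B(x_a,2\rho)$, an affine map on $E$ is a $C$-Lipschitz function of its values at $y_0,\dots,y_u$. For $y\in E$ let
\[
\phi(y)=H_{s+N}(\psi(y)\mid O,[\psi]_s).
\]
By (E1) and subadditivity, $\sum_a\phi(y_a)\ge\Delta_s-C$ for all such points $y_a$. So for some $a$ we have $\inf_{B_a}\phi\ge(\Delta_s-C)/(u+1)$.

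Since $|S_\jj(0)-X'|\le C2^{-N}$, for large $N$ we have $\PP(S_\jj(0)\in B_a)\ge\mu(B(x_a,\rho))>0$. The word $\jj$ is independent of $(O,\psi)$. Hence
\[
H_N(Z\mid\xi)=\E\,\phi(S_\jj(0))\ge c_1\Delta_s-C,
\]
where $c_1=\min_a\mu(B(x_a,\rho))/(d+1)$.

\emph{Step 4: the contradiction.} Let $\eps=c_1\gamma/(3\kappa)$. Let $\delta$ be given by Proposition \ref{prop:growth} for $\eps$ and $R$, and put $\eps_1=\delta\eps/(8k)$. These numbers do not depend on $N$ or $n$. Now fix $N$ large enough for the estimates below, and choose $s$ uniformly at random from $\mathcal S$.

By Steps 1 and 3, for large $n$ the variable $H_N(Z\mid\xi=\cdot)$ has mean at least $2\eps N$. By (E2) it is at most $2kN$. So it is at least $\eps N$ with probability at least $\eps/(2k)$. On this event, Proposition \ref{prop:growth} gives
\[
H_N(Z+AX''\mid\xi=\cdot)\ge(\alpha+\delta)N.
\]
In all cases, conditioning on $Z$ and using Lemma \ref{lem:alpha} gives the lower bound $h_N(A)-C\ge(\alpha-\eps_1)N$. Averaging (\ref{eq:linearised}) over $s$, we obtain
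\[
\frac{\overline h_{\kappa n}(L)-\overline h_{n+N}(L)}{|\mathcal S|}\ge(\alpha+3\eps_1)N-C\ge(\alpha+\eps_1)N.
\]
But $|\mathcal S|=(\kappa-1)n/N-1$, so the left side tends to $\alpha N$ as $n\to\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
We first show, by induction on the rank of $L$, that some $W\in\W$ satisfies
\begin{equation}\label{eq:induction}
\alpha(L)\ge\alpha(\Pi_W)+\dim L(W^\perp).
\end{equation}
If $L=0$, take $W=\{0\}$. Otherwise identify the image of $L$ isometrically with $\R^k$, so that $L$ is onto, and apply Proposition \ref{prop:dichotomy}. In the first alternative $L(W^\perp)=\{0\}$, and (\ref{eq:induction}) holds. In the second, $P_eL$ has smaller rank. So some $W\in\W$ satisfies
\[
\alpha(L)\ge1+\alpha(\Pi_W)+\dim P_eL(W^\perp)\ge\alpha(\Pi_W)+\dim L(W^\perp).
\]

Now let $W\in\W$ be arbitrary. By Lemma \ref{lem:invariant}, $\Pi_W\mu$ is carried by a Borel set $F$ of packing dimension $\dim\Pi_W\mu=\alpha(\Pi_W)$. Since $Lx\in L\Pi_Wx+L(W^\perp)$, the measure $L\mu$ is carried by a Lipschitz image of $F\times L(W^\perp)$. So its upper local dimension is at most $\alpha(\Pi_W)+\dim L(W^\perp)$ almost everywhere. By Proposition \ref{prop:hausdorff}, its lower local dimension is at least $\alpha(L)$ almost everywhere.

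Together with (\ref{eq:induction}), these bounds show that $L\mu$ is exact dimensional, that (\ref{eq:formula}) holds, and that
\begin{equation}\label{eq:dimalpha}
\dim L\mu=\alpha(L).
\end{equation}
The last assertion of the theorem follows from $\alpha(LO)=\alpha(L)$.
\end{proof}

\section{Images of self-similar sets}

We first construct subsystems whose transformation group is dense in $\G_0$. For each coset $c\in\G/\G_0$ choose words $\mathbf a_c$ and $\mathbf b_c$ with $T_{\mathbf a_c}\in c$ and $T_{\mathbf b_c}\in c^{-1}$. Take both to be empty when $c=\G_0$. Let $\mathcal F$ be the finite set of all words $\mathbf a_c\mathbf b_c$ and $\mathbf a_c\,i\,\mathbf b_{cT_i}$, $i\in\mathcal I$. Their orthogonal parts lie in $\G_0$. The group that they generate contains the Schreier generators $T_{\mathbf a_c}T_iT_{\mathbf a_{cT_i}}^{-1}$ of $\T\cap\G_0$, so it is dense in $\G_0$.

\begin{proof}[Proof of Theorem \ref{thm:sets}]
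Every $\nu\in\mathcal M$ is carried by $K$ and has the same family $\W$ as the original system. By Theorem \ref{thm:formula}, the minimum in the statement is $\dim L\nu$, which is at most $\dim_HL(K)$. So for the first assertion it suffices to prove that $\sup_{\mathcal M}\dim L\nu\ge\overline{\dim}_BL(K)$.

Let $\J_n$ be a maximal set of possible values of $\omega(n)$ for which the points $LS_\ii(0)$, $\ii\in\J_n$, are $2^{-n}$-separated. The balls of radius $C2^{-n}$ about these points cover $L(K)$. Hence
\[
\limsup_n\frac{\log|\J_n|}{n}\ge\overline{\dim}_BL(K).
\]
For $\ii\in\J_n$ put $\ii^*=\ii\,\mathbf b_c$, where $c$ is the coset of $T_\ii$. Fix $\ii_0\in\J_n$. The words $\ii^*$, $\ii\in\J_n$, together with the words $\ii_0^*\jj$, $\jj\in\mathcal F$, define an SS-IFS. Its ratios lie in $[2^{-n-C},2^{-n}]$, and its transformation group is dense in $\G_0$. Let $\nu_n\in\mathcal M$ be its self-similar measure with equal weights. Let $X_n$ be the corresponding random point and $\zeta$ its first letter.

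The value of $[LX_n]_n$ determines $\zeta$ up to $C$ choices. So by (E1) and (E2), for every $W\in\W$,
\[
\log|\J_n|-C\le H_n(LX_n)\le H_n(\Pi_WX_n)+n\dim L(W^\perp)+C,
\]
with $C$ independent of $W$ and $n$. The measure $\Pi_W\nu_n$ is self-similar on $W$, with the same ratios and weights as $\nu_n$. The mutual information of $\zeta$ and $\Pi_WX_n$ is at least
\[
H_n(\Pi_WX_n)-H_n(\Pi_WX_n\mid\zeta)\ge H_n(\Pi_WX_n)-C.
\]
So Theorem \ref{thm:FH} gives $\dim\Pi_W\nu_n\ge(H_n(\Pi_WX_n)-C)/(n+C)$. Combining these estimates with (\ref{eq:formula}), we get
\[
\dim L\nu_n\ge\frac{\log|\J_n|-C}{n+C}.
\]
This proves the first assertion.

Now suppose that $g'(x)=L$ with $x\in K$. Choose words $\ii_n$ such that the sets $S_{\ii_n}(K)$ shrink to $x$. By appending letters we can also ensure that $T_{\ii_n}$ tends to the identity. The derivatives of $g_n=r_{\ii_n}^{-1}\,g\circ S_{\ii_n}$ then converge to $L$ uniformly on $K$. Let $\nu\in\mathcal M$. Apply Proposition \ref{prop:hausdorff}, the lower semi-continuity of $\alpha$, and (\ref{eq:dimalpha}), all to the measure $\nu$. They give
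\[
\dim_Hg(K)\ge\liminf_n\dim_Hg_n(K)\ge\dim L\nu .
\]
Take the supremum over $\nu$.
\end{proof}

\section{Transformation groups that preserve dimension}

In this section we prove Theorems \ref{thm:criterion} and \ref{thm:irred}. The first lemma gives the sufficiency of the criterion. Its proof uses a filtration of Harder--Narasimhan type.

\begin{lem}\label{lem:HN}
Every self-similar measure $\mu$ satisfies $\dim\Pi_W\mu\ge\Phi_W(\dim\mu)$ for all $W\in\W$.
\end{lem}

\begin{proof}
Put $f(U)=\dim\Pi_U\mu=\alpha(\Pi_U)$ for $U\in\W$. This function is lower semi-continuous and $\G$-invariant. If $U\subseteq U'$, then $0\le f(U')-f(U)\le\dim U'-\dim U$ by (\ref{eq:formula}). The submodularity of Shannon entropy and (E1) give
\[
f(U+U')+f(U\cap U')\le f(U)+f(U').
\]

We construct $\G$-invariant subspaces $\{0\}=U_0\subsetneq\dots\subsetneq U_q=\R^d$. Given $U_{j-1}\neq\R^d$, let
\[
\theta_j=\min\Big\{\frac{f(U)-f(U_{j-1})}{\dim U-\dim U_{j-1}}:U\in\W,\ U\supsetneq U_{j-1}\Big\}\in[0,1].
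\]
The minimum exists by compactness. By submodularity, the sum of two minimisers is a minimiser. So there is a largest minimiser $U_j$, and it is $\G$-invariant. Testing the definition of $\theta_j$ with $U_{j+1}$ shows that $\theta_j\le\theta_{j+1}$. Put $\theta_0=0$ and $\theta_{q+1}=1$.

Let $w_j=\dim(W\cap U_j)$. By submodularity and the definition of $\theta_j$,
\[
f(W\cap U_j)-f(W\cap U_{j-1})\ge f\big((W\cap U_j)+U_{j-1}\big)-f(U_{j-1})\ge\theta_j(w_j-w_{j-1}).
\]
Note that $w_q-w_j=\dim\Pi_W(U_j^\perp)$. Summation by parts therefore gives
\[
f(W)\ge\sum_{j=0}^q(\theta_{j+1}-\theta_j)\dim\Pi_W(U_j^\perp),\qquad
f(\R^d)=\sum_{j=0}^q(\theta_{j+1}-\theta_j)\dim U_j^\perp .
\]
The lemma follows from the definition and the convexity of $\Phi_W$.
\end{proof}

For necessity we need well-separated digit sets with many exact coincidences.

\begin{lem}\label{lem:digits}
Let $\Lambda\subseteq\R$ be finite and let $\eps>0$. There are arbitrarily small $\rho>0$ for which some $\rho$-separated set $B\subseteq[-1,1]$ satisfies $|B|\ge\rho^{-1+\eps}$ and $|B'|\le\rho^{-1-\eps}$, where
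\[
B'=\{c_1b_1+\dots+c_db_d:c_i\in\Lambda\cup\{0\},\ b_i\in B\}.
\]
\end{lem}

\begin{proof}
Let $\Gamma_n$ be the additive group generated by $1$ and the products of at most $n$ elements of $\Lambda$. It is free abelian, and its rank $q_n$ grows at most polynomially. So $q_{n+1}<(1+\eps)q_n$ for some $n$. Let $B_0$ consist of the elements of $\Gamma_n$ whose coordinates in a fixed basis lie in $\{1,\dots,N\}$. Then $|B_0|=N^{q_n}$ and $|B_0'|\le(CN)^{q_{n+1}}$. Fix $N$ so large that $|B_0'|\le|B_0|^{1+\eps}$. The constants below may depend on $B_0$.

Let $j$ be large and put $\delta=|B_0|^{-j}$. Choose $t_1,\dots,t_j$ independently and uniformly from $[0,1]$. For two distinct strings in $B_0^j$, the sums $\sum_it_ib_i$ are within $\delta$ of each other with probability at most $C\delta$. So for some choice of the $t_i$, the graph joining such strings has average degree at most $C$. It then has an independent set of size at least $|B_0|^j/(C+1)$. Divide the corresponding sums by $Cj$, to obtain a set $B\subseteq[-1,1]$, and put $\rho=\delta/(Cj)$. We have $|B'|\le|B_0'|^j$, so both estimates hold for large $j$.
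\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
(iii)$\Rightarrow$(i). The convex function $\Phi_W$ is non-negative and vanishes at $0$. Also $\Phi_W(x)\ge x+\dim W-d$, with equality at $x=d$. So its slopes lie in $[0,1]$. By Lemma \ref{lem:HN} and (iii),
\[
\dim\Pi_W\mu+l-\dim(M\cap W)\ge\Phi_W(\dim\mu)+l-\Phi_W(l)\ge\min\{\dim\mu,l\}
\]
for every $W\in\W$. Now (i) follows from (\ref{eq:formula}), since the upper bound is trivial.

(i)$\Rightarrow$(ii). We may assume that $K$ is not a point. By \cite[Proposition 1.8]{Farkas}, $K$ contains strongly separated self-similar sets, with transformation group dense in $\T$, whose dimensions approach $\dim_HK$. Apply (i) to their self-similar measures of full dimension.

(ii)$\Rightarrow$(iii). Suppose that $\dim(M\cap W)>\Phi_W(l)$ for some $W\in\W$. The graph of $\Phi_W$ is a polygonal line with integer vertices. So there are $\G$-invariant subspaces $F_1,\dots,F_n$, with repetitions allowed, such that
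\[
\sum_{i=1}^n\dim F_i=nl,\qquad\sum_{i=1}^n\dim\Pi_W(F_i)=n\Phi_W(l).
\]
Let $Q_i:\R^{\dim F_i}\to F_i$ be linear isometries. Let $\Lambda$ be the set of entries of the matrices $\Pi_{W'}Q_i$, where $W'$ runs over the finite $\G$-orbit of $W$. Take $\eps$ small, and then $\rho$ small and $B$ as in Lemma \ref{lem:digits}. Put
\[
\sigma=\frac{\rho}{4\sqrt d},\qquad r=\sigma^n,\qquad A=\sum_{i=1}^n\sigma^{i-1}Q_i\big(B^{\dim F_i}\big).
\]
Let $O_1,\dots,O_q$ generate a dense subgroup of the compact Lie group $\G$. Consider the SS-IFS consisting of the maps $x\mapsto rx+a$, $a\in A$, and $rO_1,\dots,rO_q$. It has $\overline\T=\G$. Let $K$ be its attractor.

The sets $Q_i(B^{\dim F_i})$ are $\rho$-separated and have diameter at most $2\sqrt d$. By the choice of $\sigma$, it follows that $|A|=|B|^{nl}$ and that the homotheties alone satisfy the strong separation condition. Hence $\dim_HK\ge(1-2\eps)l$ when $\rho$ is small.

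The matrix $\Pi_{W'}Q_i$ has rank $\dim\Pi_W(F_i)$, because $F_i$ is $\G$-invariant. A vector in its image is determined by that many of its coordinates. Therefore
\[
|\Pi_{W'}(A)|\le D:=\rho^{-(1+\eps)n\Phi_W(l)}
\]
for all $W'$ in the orbit. Since $\Pi_WT_\ii=T_\ii\Pi_{T_\ii^{-1}W}$, appending a letter to $\ii$ changes the pair $(\Pi_WS_\ii(0),T_\ii)$ in at most $D+q$ ways. So $\Pi_W(K)$ is covered by $(D+q)^j$ balls of radius $O(r^j)$. For small $\rho$ this gives $\overline{\dim}_B\Pi_W(K)\le(1+\eps)\Phi_W(l)+\eps$. Thus
\[
\dim_H\Pi_M(K)\le(1+\eps)\Phi_W(l)+\eps+l-\dim(M\cap W)<(1-2\eps)l
\]
if $\eps$ is small enough. This contradicts (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irred}]
The upper bounds in (i) and (ii) hold because $g$ is Lipschitz on $K$ and takes values in $\R^l$. As $\W=\{\{0\},\R^d\}$, formula (\ref{eq:formula}) gives $\dim L\nu=\min\{\dim\nu,l\}$ for every $L$ of rank $l$, both for $\nu=\mu$ and for $\nu\in\mathcal M$. So (ii) follows from (\ref{eq:dimalpha}) and Proposition \ref{prop:hausdorff}. Theorem \ref{thm:sets} applied to the identity gives $\sup_{\mathcal M}\dim\nu=\dim_HK$. Applied to $g'(x)$, it then gives (i).

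For the converse, take $W\in\W$ with $0<\dim W<d$. Choose $M\in G_{d,l}$ that contains $W$ or is contained in it. By convexity,
\[
\Phi_W(l)\le\frac ld\dim W<\min\{l,\dim W\}=\dim(M\cap W).
\]
So condition (iii) of Theorem \ref{thm:criterion} fails, and hence so does (ii).
\end{proof}

\section{Examples and questions}

The first example shows that Theorem \ref{thm:irred} cannot be obtained from a projection theorem for general sets along the orbit.

\begin{example}\label{ex:matrices}
Let $SO(3)\times SO(3)$ act on the space $\R^9$ of $3\times3$ matrices by $x\mapsto O_1xO_2^{-1}$. This action is irreducible, so Theorem \ref{thm:irred} applies in every rank. Let $L$ send a matrix to its first row. Let $F$ be the three-dimensional space of matrices whose last two columns vanish. Then $L$ has rank $3$, but $LO(F)$ is a line for every $O$ in the group. In view of \cite{GGW}, the orbit of $L$ contains no curve of the kind required in \cite{AS}.
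\end{example}

\begin{example}
Let $\G=SO(2)\times SO(2)$ act on $\R^4=W_1\oplus W_2$. Algom and Shmerkin \cite{AS} asked whether dimension is preserved for an open set of planes $M$. Here $\W=\{\{0\},W_1,W_2,\R^4\}$. By Theorem \ref{thm:criterion}, $\Pi_M$ preserves the dimension of all self-similar measures with this group exactly when $M\cap W_1=M\cap W_2=\{0\}$. This is an open dense subset of $G_{4,2}$.
\end{example}

Formula (\ref{eq:formula}) becomes false if $\mu$ is simply replaced by $K$. So the supremum in Theorem \ref{thm:sets} is needed.

\begin{example}
Let $T$ be an irrational rotation of $\R^2$. On $\R\times\R^2$ take twenty strongly separated maps $(x,y)\mapsto(x/10+a_i,\,Ty/10+b_i)$, with $a_1=1$ and $a_i=0$ otherwise. Then $t=\dim_HK=\log20/\log10$, and the projection of $K$ to the first axis has dimension $t-1$. Let $M$ be a plane containing this axis. Checking the four invariant subspaces gives
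\[
\min_{W\in\W}\{\dim_H\Pi_W(K)+\dim\Pi_M(W^\perp)\}=t.
\]
However, the cylinders of length $n$ in which the letter $1$ occurs at most $n/4$ times have at most $2^{0.9n}$ different projections to the first axis. Their projections to $M$ are therefore covered by $O(2^{0.9n}10^n)$ balls of radius $10^{-n}$. The remaining cylinders number at most $20^{cn}$, for some $c<1$. Hence $\dim_H\Pi_M(K)<t$.
\end{example}

Under the dense orbit hypothesis Farkas also proved that $\mathcal H^t(g(K))=0$, where $t=\dim_HK$ \cite[Theorem 1.5]{Farkas}. This conclusion does not extend to all irreducible groups.

\begin{example}
Let $\G\cong SO(3)$ act irreducibly on $\R^5$, and let $L$ have rank $4$. The closed cone $\G(\ker L)$ has dimension at most $4$, so there is a vector $z$ outside it. Let $T_1,T_2$ generate a dense subgroup of $\G$, and put $S_1(x)=rT_1x$ and $S_2(x)=rT_2x+z$. For small $r$ this system is strongly separated. The difference of any two distinct points of $K$ is a multiple of a vector within $O(r)$ of $\G z$. So $L$ is bi-Lipschitz on $K$, and $\mathcal H^t(L(K))>0$.
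\end{example}

Jin and Sahlsten \cite{JS} proved that if $\G=SO(d)$, $d\ge3$, and $\dim_HK>l$, then every projection of $K$ of rank $l$ has positive Lebesgue measure. Our method detects only dimension.

\begin{question}
Does the same conclusion hold whenever $\G_0$ is semisimple and irreducible?
\end{question}

\end{document}
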